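# Tensor Singular Value Decomposition under Arbitrary Noise at the Gaussian Threshold

Claude

*Autonomous unpublished manuscript*

## Abstract

We study tensor singular value decomposition with no distributional assumption on the noise. One observes a low-rank tensor of order $d\ge 3$ and dimension $p$, with $s$-sparse or dense loadings, plus an arbitrary tensor. The only randomness is that the rows of the loadings are randomly labelled and signed. We propose a polynomial-time procedure, filtered network contraction for SVD (FINC-SVD). For fixed rank and condition number, it attains the error bound of exhaustive least squares once the signal strength exceeds $p^{\epsilon}\sigma\min(s,\sqrt p)^{d/2}$, where $\sigma$ is the root mean square of the noise entries. Up to the factor $p^\epsilon$, this is the conjectured computational threshold for i.i.d. Gaussian noise. When the noise makes a rank-one signal unidentifiable, the procedure still returns a polynomial-size list containing an accurate estimate. Tensor PCA and overcomplete random tensor decomposition of every order are both special cases.

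## 1 Introduction

Tensor SVD seeks a low-rank tensor $\mathbf X\in\mathbb R^{p\times\cdots\times p}$ of order $d$, and its singular subspaces, from an observation $\mathbf Y=\mathbf X+\mathbf Z$. Let $\lambda$ be the least nonzero singular value of the matricizations of $\mathbf X$.

For i.i.d. $N(0,\sigma^2)$ noise the problem is well understood. Dense loadings can be estimated efficiently when $\lambda/\sigma$ exceeds roughly $p^{d/4}$ (Richard and Montanari, 2014; Hopkins et al., 2015; Zhang and Xia, 2018). For $s$-sparse loadings, STAT-SVD (Zhang and Han, 2019) is rate-optimal when $\lambda/\sigma\gtrsim (s^d\log p)^{1/2}$. Average-case reductions and low-degree bounds for rank-one models indicate that $\min(s,\sqrt p)^{d/2}$ is the limit for polynomial-time methods (Zhang and Xia, 2018; Brennan and Bresler, 2020; Choo and d'Orsi, 2021; Luo and Zhang, 2022).

These guarantees depend heavily on the noise model. The Gaussian noise in the unfolded Gram matrix has magnitude $\sigma^2p^{d-1}$, far above the signal. It is harmless only because it is close to a multiple of the identity. Later work allows unequal variances (Zhang et al., 2022; Zhou and Chen, 2025) or heavy tails (Ding et al., 2020; Auddy and Yuan, 2022; d'Orsi et al., 2023), but still relies on independence within the noise. Robust decomposition algorithms allow deterministic errors, provided a matricization of the error is smaller than the signal (Ma et al., 2016; Schramm and Steurer, 2017). Given only a bound on the spectral norm $\|\mathbf Z\|$, known approximation algorithms need $\lambda$ of order $p^{(d-2)/2}\|\mathbf Z\|$, up to logarithms (He et al., 2010; So, 2011). For Gaussian noise, $p^{(d-2)/4}\|\mathbf Z\|$ suffices.

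Matrix SVD has no such difficulty, since classical perturbation bounds hold for every noise matrix. It is therefore natural to ask whether the Gaussian threshold for tensors is a feature of the problem or of the Gaussian model.

In this article we show that the threshold holds for **every** noise tensor, as long as the noise does not depend on the labelling and signs of the loadings. Put $\sigma^2=\|\mathbf Z\|_F^2/p^d$ and suppose $\lambda\ge p^\epsilon\sigma\min(s,\sqrt p)^{d/2}$. We obtain the following in polynomial time.

1. The estimation error is at most a constant times the sparse spectral norm of $\mathbf Z$ (Theorem 1).
2. A rank-one signal is list-recovered even if the noise contains much stronger rank-one components (Theorem 2).
3. If $\|\mathbf Z\|$ is below a constant multiple of $\lambda$, the error is of order $\sigma\sqrt p$, the dense Gaussian minimax rate (Theorem 3).

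To our knowledge, no efficient method was known to reach the exponent $d/4$ without distributional or certifiable structure in the noise.

The list formulation follows work on untrusted data and semirandom planted clique (Charikar et al., 2017; Buhai et al., 2023). Tensor networks were used for random tensor decomposition by Hopkins et al. (2016) and Moitra and Wein (2019). Our rounding by clipping and random contraction is due to Ma et al. (2016) and Schramm and Steurer (2017), and Hopkins et al. (2019) apply such rounding after lifting to higher order. Our coordinate splitting is related to the color coding in Ding et al. (2020). The new ingredient is a long network of spectrally filtered blocks of $\mathbf Y$. In it, the signal separates from an arbitrary noise tensor as an approximate direct summand.

Section 2 states the model and Section 3 describes the procedure. Section 4 contains the results. Their proofs are in Section 5, with three lemmas deferred to Section 6.

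## 2 Problem Formulation

### 2.1 Notations and Preliminaries

We write $\mathcal M_k$ for mode-$k$ matricization, $\times_k$ for the mode-$k$ product, and $\llbracket\mathbf S;U_1,\dots,U_d\rrbracket=\mathbf S\times_1U_1\cdots\times_dU_d$. The set of $p\times r$ matrices with orthonormal columns is $\mathbb O_{p,r}$. The Kronecker product of the $U_l$ over $l\neq k$ is $U_{-k}$, and $\mathrm{SVD}_r(A)$ collects $r$ leading left singular vectors of $A$.

The multilinear form of a tensor is $\mathbf W(x_1,\dots,x_d)$, and a dot leaves an argument open. Its maximum over unit vectors is $\|\mathbf W\|$. Its maximum over $s$-sparse unit vectors is $\|\mathbf W\|_{(s)}$. Splitting vectors into $s$-sparse pieces gives
$$\|\mathbf W\|_{(qs)}\le q^{d/2}\|\mathbf W\|_{(s)}\qquad(q\in\mathbb N).\tag{1}$$

A *tensor network* is a collection of tensors, called nodes, whose indices are called legs. Some legs are joined in pairs and summed over. We use one elementary fact repeatedly. Attaching $\mathbf W$ to another tensor along the mode-$k$ leg of $\mathbf W$ multiplies the Frobenius norm by at most $\|\mathcal M_k(\mathbf W)\|\le\|\mathbf W\|_F$.

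The parameters $d\ge3$, $r\ge1$, $\kappa\ge1$, $\epsilon\in(0,1/4]$ and an accuracy parameter $\delta$ are fixed, and $p\to\infty$. Constants $C,c$ and all $o(1)$ terms depend only on these parameters. Running times count arithmetic operations, matrix SVDs and Gaussian samples.

### 2.2 Tensor SVD Model with Arbitrary Noise

We observe
$$\mathbf Y=\mathbf X+\mathbf Z,\qquad \mathbf X=\llbracket\mathbf S;U_1,\dots,U_d\rrbracket,\qquad U_k=\Pi_kU_k^0 .\tag{2}$$
The core $\mathbf S$, the matrices $U_k^0\in\mathbb O_{p,r_k}$ with $r_k\le r$, and the noise $\mathbf Z$ are deterministic and unknown. The $\Pi_k$ are independent, uniformly random signed permutation matrices. Define
$$\lambda=\min_k\sigma_{r_k}(\mathcal M_k(\mathbf X)),\qquad \sigma=p^{-d/2}\|\mathbf Z\|_F,\qquad s_*=\min(s,\sqrt p),$$
where $p^\epsilon\le s\le p$. We assume:

- **(C1)** Each $U_k^0$ has at most $s$ nonzero rows, and each row has squared norm at most $(\log p)^2/s_*$.
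- **(C2)** $0<\|\mathbf X\|_F\le\kappa\lambda$.
- **(C3)** $\lambda\ge p^{\epsilon}\sigma s_*^{d/2}$.

Dense loadings correspond to $s=p$. The procedure is given $s$, the ranks and the fixed parameters, but not $\sigma$ or $\lambda$.

**Remark 1.** By conditioning, (2) covers any random $\mathbf Z$ independent of the loadings. It includes loadings that are Haar distributed on a uniformly random support, which satisfy (C1) with probability $1-o(1)$. It also covers *fixed* loadings when the law of $\mathbf Z$ is invariant under signed permutations of each mode. In that case the statistician applies the $\Pi_k$ to the data.

## 3 The FINC-SVD Procedure

Set
$$L=\lceil2/\epsilon\rceil+1,\qquad\theta=p^{(d-2)/4-\epsilon/2},\qquad\gamma_0=\tfrac12\big(2\kappa r^{(d-1)/2}\big)^{-2L},$$
and fix $\delta\in(0,\gamma_0/5]$. Steps 1–5 build lists $\mathcal L_1,\dots,\mathcal L_d$ of vectors of norm at most one. We describe them for mode 1; the other modes are handled by exchanging roles. Step 6 turns the lists into an estimator.

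**Step 1 (Scale).** Consider every integer power $\bar\lambda$ of $1+\delta/L$ in $[p^{-d}\|\mathbf Y\|_F,\,4\|\mathbf Y\|_F]$. On input $\mathbf Y/\bar\lambda$, run Steps 2–4 if $s>\sqrt p$, and Step 5 otherwise. Pool all outputs.

**Step 2 (Splitting and filtering).** The network has *spine* nodes $v_1,\dots,v_L$ and *pendant* nodes $v_1',\dots,v_L'$. Each node has one leg of each mode, and a joined pair counts as one leg.

- Join $v_t$ to $v_t'$ along mode 3.
- Join $v_t$ to $v_{t+1}$ along mode 2 for odd $t$, and along mode 1 for even $t$.

The mode-1 and mode-2 legs of the spine nodes are $e_0,\dots,e_L$ in order. The first one, $e_0$, has mode 1.

Split $\{4,\dots,d\}$ into $K_1$ and $K_2$ of sizes $\lfloor(d-3)/2\rfloor$ and $\lceil(d-3)/2\rceil$.

- The *upper* legs are those of $v_t$ with mode in $K_1$ and those of $v_t'$ with mode in $\{1\}\cup K_2$.
- The *lower* legs are those of $v_t$ with mode in $K_2$ and those of $v_t'$ with mode in $\{2\}\cup K_1$.

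For $d=3$, with $+$ for upper and $-$ for lower, the network is:

```
e0 --- v1 ------ v2 ------ ... ------ vL --- eL
       |         |                    |
       v1'       v2'                  vL'
      /  \      /  \                 /  \
     +    -    +    -               +    -
```

Give each leg $e$ a coordinate set $J_e\subset[p]$, with disjoint sets for distinct legs of the same mode. Take $|J_{e_0}|=\lceil(1-\delta)p\rceil$, and $|J_e|=\lfloor\delta p/(4dL)\rfloor$ otherwise. For a node $v$, let $\mathbf Y^v$ be the subtensor on the product of its sets $J_e$, multiplied by $\prod_e(p/|J_e|)^{1/2}$.

For a matrix $A$ define the filter
$$F(A)=(I+\theta^{-2}AA^\top)^{-1}.$$
The *filtered modes* are 1 and 2 for a spine node, and 3 for a pendant node. Obtain $\tilde{\mathbf Y}^v$ by multiplying $\mathbf Y^v$ along each filtered mode $k$ by $F(\mathcal M_k(\mathbf Y^v))$.

**Step 3 (Contraction and clipping).** Place $\tilde{\mathbf Y}^v$ at each node and contract the network. View the result as an order-three tensor
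$$\mathbf C\in\mathbb R^{J_{e_0}}\otimes H_+\otimes H_-,$$
where $H_+$ groups the upper legs together with $e_L$, and $H_-$ groups the lower legs. Replace each singular value $x$ of $\mathcal M_2(\mathbf C)$ by $\min(x,1)$. Then do the same to the mode-3 matricization of the result. Call the outcome $\mathbf T$.

**Step 4 (Random contraction).** Repeat the following $\lceil p^{10dL/\delta^2}\rceil$ times. Draw a standard Gaussian $g\in\mathbb R^{J_{e_0}}$ and compute a leading singular pair $(y,z)$ of the matrix $\mathbf T(g,\cdot,\cdot)$. Add $\mathbf T(\cdot,y,z)$, padded with zeros, to $\mathcal L_1$.

**Step 5 (Very sparse loadings).** Put $\tau=p^{-\epsilon/2}s^{-d/2}$ and $m=\lceil4/\epsilon\rceil$. Call an entry *large* if its absolute value is at least $\tau$. Call $i\in[p]$ *crowded* if the $i$th mode-1 slice of the input has more than $2p^{d-1-\epsilon/2}$ large entries.

For every choice of $m$ groups of $r_1$ mode-1 fibers, form the set
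$$\hat I_1=\{i\text{ not crowded}:\ \text{each group has a fiber whose }i\text{th entry is large}\}.$$
For every combination $(\hat I_1,\dots,\hat I_d)$, zero out the input outside $\hat I_1\times\cdots\times\hat I_d$. Add the $r_k$ leading left singular vectors of its mode-$k$ matricization, with both signs, to $\mathcal L_k$.

**Step 6 (Selection).** Let $q=\lceil4/\gamma_0^2\rceil$. Obtain $\mathcal L_k'$ by keeping only the $qs$ largest entries, in absolute value, of each vector in $\mathcal L_k$.

For every tuple $x_{-k}\in\prod_{l\ne k}\mathcal L_l'$, contract $\mathbf Y$ with $x_{-k}$ and keep the $s$ largest entries. These vectors form a set $\mathcal W_k$.

A *candidate* is a tensor $\llbracket\mathbf Y;\hat P_1,\dots,\hat P_d\rrbracket$, where $\hat P_k$ projects onto the span of $r_k$ vectors from $\mathcal W_k$. Return the candidate $\hat{\mathbf X}$ closest to $\mathbf Y$ in Frobenius norm, together with $\hat U_k=\mathrm{SVD}_{r_k}(\mathcal M_k(\hat{\mathbf X}))$.

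The network has a constant number of legs and every enumeration has polynomial size. The total running time is therefore $p^{C}$.

## 4 Theoretical Analysis

Probabilities refer to the $\Pi_k$ and to the randomness of the procedure. All statements are uniform over $\mathbf Z$, $\mathbf S$ and $U_k^0$.

**Theorem 1 (Estimation under arbitrary noise).** *Under (C1)–(C3), with probability $1-o(1)$,*
$$\|\hat{\mathbf X}-\mathbf X\|_F\le C\|\mathbf Z\|_{(s)},\qquad \max_k\|\sin\Theta(\hat U_k,U_k)\|_F\le C\|\mathbf Z\|_{(s)}/\lambda .$$

**Remark 2 (Sharpness).** For i.i.d. Gaussian noise, $\|\mathbf Z\|_{(s)}\lesssim\sigma\sqrt{s\log(ep/s)}$. At fixed rank this matches the minimax lower bound of Zhang and Han (2019, Theorem 3). The exponent in (C3) is the one believed necessary for Gaussian noise, on the conditional evidence cited in Section 1.

Some dependence on $\|\mathbf Z\|_{(s)}$ is unavoidable. If $\mathbf Z$ is an independent copy of a rank-one $\mathbf X$, the two are exchangeable given $\mathbf Y$. Every estimator then has error at least $\|\mathbf X-\mathbf Z\|_F/2$ with probability at least $1/2$.

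In such a case one can only hope for a list. The next result places no bound on $\|\mathbf Z\|_{(s)}$.

**Theorem 2 (List recovery).** *Let $r_1=\dots=r_d=1$, write $U_k=u_k$, and assume (C1)–(C3). With probability $1-o(1)$, each polynomial-size list $\mathcal L_k$ contains a vector $x$ with $\|x\|\le1$ and $\langle x,u_k\rangle\ge1-7\delta$.*

**Remark 3 (Matrices are different).** Theorem 2 fails for $d=2$. Take $Y=GH^\top$ with independent standard Gaussian $G,H\in\mathbb R^{p\times n}$ and $n=\lceil\sqrt p\rceil$. Regard the first rank-one term as the signal. For orthogonal $O$, the pair $(GO,HO)$ has the same law and the same product. Thus the first column of $G$ is determined only up to a uniform rotation in $n$ dimensions, and no polynomial-size list correlates with it.

For the next result, start from $\hat U_k$ and run $\lceil d\log_2p\rceil$ rounds of high-order orthogonal iteration (De Lathauwer et al., 2000). Each round updates all modes simultaneously by
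$$\hat U_k\leftarrow\mathrm{SVD}_{r_k}\big(\mathcal M_k(\mathbf Y)\hat U_{-k}\big).$$
Call the outputs $\check U_k$, and let $\check{\mathbf X}$ be the projection of $\mathbf Y$ onto their spans.

**Theorem 3 (The Gaussian rate).** *There is $c_0>0$ such that the following holds under (C1)–(C3) and $\|\mathbf Z\|\le c_0\lambda$. For every $\omega\ge1$, with probability at least $1-\omega^{-2}-o(1)$,*
$$\|\check{\mathbf X}-\mathbf X\|_F\le C\omega\sigma\sqrt p,\qquad\max_k\|\sin\Theta(\check U_k,U_k)\|_F\le C\omega\sigma\sqrt p/\lambda .$$

**Corollary 1.** *Let $s=p$ and assume (C1) and (C2). If $\lambda\ge p^{(d-2)/4+\epsilon}\|\mathbf Z\|$, the conclusions of Theorems 1 and 3 hold.*

**Corollary 2 (Overcomplete decomposition).** *Let*
$$\mathbf Y=\mathbf W+\sum_{j=1}^Ru_1^j\otimes\cdots\otimes u_d^j,$$
*with independent uniform unit vectors $u_k^j$ and an arbitrary fixed $\mathbf W$. Suppose $\max(R,\|\mathbf W\|_F^2)\le p^{d/2-3\epsilon}$. Run the procedure with rank one and $s=p$. With probability $1-o(1)$, for all but an $o(1)$ fraction of the $j$, each $\mathcal L_k$ contains a vector whose inner product with $u_k^j$ is at least $1-7\delta$.*

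For $\mathbf W=0$, the exponent $d/2$ is known for $d=3,4$ (Ge and Ma, 2015; Ma et al., 2016). Jha et al. (2026) describe it as folklore for general $d$, and Wein (2023) gives low-degree evidence that it is optimal. In Corollary 2 the perturbation may be as large in Frobenius norm as the whole sum.

Theorems 1 and 2 rest on the following property of the lists.

**Proposition 1.** *Under (C1)–(C3), the following holds with probability $1-o(1)$. For every $k$ and every unit $a\in\mathrm{span}(U_k)$, some $x\in\mathcal L_k$ has $\langle x,a\rangle\ge\gamma_0$. If all $r_k=1$, then $\gamma_0$ may be replaced by $1-7\delta$.*

**Remark 4 (Idea of the proof).** Normalize $\|\mathbf X\|_F\approx1$. Because of the filter, attaching a noise node multiplies the squared norm of a network by at most $\theta^2$. Because of the splitting, the signal subspaces on different legs are conditionally independent. Projecting one leg of a noise node onto its signal subspace therefore gains a factor of order $1/p$.

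A spine and pendant pair has $d-2$ upper legs, and $\theta^4p^{-(d-2)}=p^{-2\epsilon}$. So projecting the upper legs removes almost everything except the pure signal term, and the same holds for the lower legs. The remainder of $\mathbf C$ may be huge, but it is orthogonal to the signal on both sides. Clipping reduces it to the scale of the signal and leaves the signal intact.

**Remark 5 (Scope).** The exponent of the running time is large, and we make no practical claim for the procedure. Unlike Zhang and Han (2019), we keep the Tucker rank and the condition number fixed. We do not treat noise chosen after seeing the $\Pi_k$.

## 5 Proofs

### 5.1 Reduction to the correct scale

By Lemma 1(a), $\mathbb E\langle\mathbf Z,\mathbf X\rangle^2\le r^d\sigma^2\|\mathbf X\|_F^2$. By (C3), $\sigma\le p^{-\epsilon}\|\mathbf X\|_F$. Hence, with probability $1-o(1)$,
$$\|\mathbf X\|_F/2\le\|\mathbf Y\|_F\le p^d\|\mathbf X\|_F .$$
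On this event, Step 1 tries the smallest power $\bar\lambda$ of $1+\delta/L$ that is at least $\|\mathbf X\|_F$. This value is deterministic. In proving Proposition 1 we may therefore assume
$$(1+\delta/L)^{-1}\le\|\mathbf S\|_F\le1,\qquad\lambda\ge\frac1{2\kappa},\qquad\sigma\le p^{-\epsilon}s_*^{-d/2}.\tag{3}$$
By symmetry it suffices to treat $k=1$.

### 5.2 Proof of Proposition 1 when $s>\sqrt p$

Here (3) and $\epsilon\le1/4$ give
$$\|\mathbf Z\|_F^2\le p^{d/2-2\epsilon}=p^{1-\epsilon}\theta^2,\qquad\theta^2\ge p^\epsilon.\tag{4}$$

**Step 1 (Independent legs).** For a leg $e$ of mode $k$, put
$$V_e=(p/|J_e|)^{1/2}\,(U_k)_{[J_e,:]},$$
and let $P_e$ project onto its column span. By Lemma 1(b) and (C1), with probability $1-o(1)$ we have $\|V_e^\top V_e-I\|=o(1)$ for all $e$.

Apply a further independent uniform signed permutation to the rows within each $J_e$. This does not change the joint law of the $U_k$ or the matrices $V_e^\top V_e$. Condition on the loadings before this extra permutation, and assume the event above. The $V_e$ are now independent, with $\|V_e\|\le2$. By Lemma 1(a), any tensor $\mathbf W$ that has leg $e$ and is independent of $V_e$ satisfies
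$$\mathbb E\|\mathbf W\times_eV_e^\top\|_F^2\le\frac Cp\,\mathbb E\|\mathbf W\|_F^2,\qquad \mathbb E\|\mathbf W\times_eP_e\|_F^2\le\frac Cp\,\mathbb E\|\mathbf W\|_F^2.\tag{5}$$

At each node, $\mathbf Y^v=\mathbf X^v+\mathbf Z^v$. Here $\mathbf X^v$ is $\mathbf S$ multiplied by $V_e$ on each leg of $v$. The tensor $\mathbf Z^v$ is deterministic, and $\|\mathbf Z^v\|_F\le C\|\mathbf Z\|_F$.

**Step 2 (The filters barely depend on the signal).** Define $\tilde{\mathbf X}^v$ and $\tilde{\mathbf Z}^v$ by applying the deterministic filters $F(\mathcal M_k(\mathbf Z^v))$ to $\mathbf X^v$ and $\mathbf Z^v$ along the filtered modes. Write
$$\tilde{\mathbf Y}^v=\tilde{\mathbf X}^v+\tilde{\mathbf Z}^v+\boldsymbol\Delta^v .$$
We call these the *signal*, *noise* and *remainder* parts of the node. Filters are contractions and $\|F(A)A\|\le\theta$. Hence
$$\|\tilde{\mathbf X}^v\|_F\le C,\qquad\|\mathcal M_k(\tilde{\mathbf Z}^v)\|\le\theta\quad\text{for each filtered mode }k.\tag{6}$$

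Swap the at most two filters one at a time and apply Lemma 2. This gives $\mathbb E\|\boldsymbol\Delta^v\|_F^2\le Cp^{-\epsilon}\theta^{-2}$. So, with probability $1-o(1)$, every node satisfies
$$\|\boldsymbol\Delta^v\|_F\le p^{-\epsilon/4}/\theta.\tag{7}$$
Redefine $\boldsymbol\Delta^v$ to be zero when (7) fails for $v$. This changes $\mathbf C$ only with probability $o(1)$. Now (7) always holds, and $\boldsymbol\Delta^v$ still depends only on the $V_e$ of the legs of $v$.

**Step 3 (Projecting one side isolates the signal).** Let $P_+$ be the projector on $H_+$ that acts as $P_e$ on each upper leg and as the identity on $e_L$. Let $P_-$ act as $P_e$ on each lower leg. Let $\mathbf C^X$ be the network with the signal part at every node. We claim that
$$\mathbb E\|\mathbf C\times_2P_+-\mathbf C^X\|_F^2+\mathbb E\|\mathbf C\times_3P_--\mathbf C^X\|_F^2\le Cp^{-\epsilon/2}.\tag{8}$$

We treat $P_+$. Let $h$ be the number of upper legs of a spine node, so that its pendant has $d-2-h$. We use only that
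$$(d-4)/2\le h\le(d-2)/2.\tag{9}$$
The same relations hold for the lower legs, so the argument for $P_-$ is identical.

Expand $\mathbf C$ into $3^{2L}$ terms by choosing one part at each node. Upper legs are unfiltered, so $P_+$ fixes the all-signal term $\mathbf C^X$. Fix any other term and condition on $V_{e_0},\dots,V_{e_L}$.

Let $\mathbf G_t$ be the contraction of the chosen parts at $v_t$ and $v_t'$, with $P_e$ applied to their upper legs. The $\mathbf G_t$ are conditionally independent. View $\mathbf G_t$ as a family of matrices $G_{t,\nu}$, with rows indexed by $J_{e_{t-1}}$ and columns by $J_{e_t}$, where $\nu$ indexes the upper and lower legs. The projected term is the family of products $G_{1,\nu_1}\cdots G_{L,\nu_L}$. Put
$$\phi_t=\mathbb E\|\mathbf G_t\|_F^2,\qquad \rho_t=\max\Big\{\Big\|\mathbb E\sum_\nu G_{t,\nu}G_{t,\nu}^\top\Big\|,\ \Big\|\mathbb E\sum_\nu G_{t,\nu}^\top G_{t,\nu}\Big\|\Big\}.$$
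Then $\rho_t\le\phi_t\le p\rho_t$. Start from any $t_0$ and attach the other factors one at a time, on the left and on the right. Independence gives
$$\mathbb E\|\text{projected term}\|_F^2\le\phi_{t_0}\prod_{t\ne t_0}\rho_t.\tag{10}$$

*Suppose $v_t$ carries its noise part.* To bound $\rho_t$, contract $\mathbf G_t$ with a fixed unit vector on $e_{t-1}$ or on $e_t$, and bound the expected squared norm. By (6), the spine node then has norm at most $\theta$. By (5), projecting its upper legs leaves expected squared norm at most $C\theta^2p^{-h}$. There are three choices for the pendant.

- *Noise.* Attaching it costs $\theta^2$ by (6). Projecting its upper legs gains $Cp^{-(d-2-h)}$ by (5). The total is $C\theta^4p^{-(d-2)}=Cp^{-2\epsilon}$.
- *Signal.* The joining leg $e$ is contracted with $FV_e$ for a deterministic contraction $F$, which gains $C/p$ by (5). The core and the other factors cost $C$. By (9), the total is $C\theta^2p^{-h-1}\le Cp^{-\epsilon}$.
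- *Remainder.* By (7), the total is at most $\theta^2\cdot p^{-\epsilon/2}\theta^{-2}=p^{-\epsilon/2}$.

In all three cases $\rho_t\le Cp^{-\epsilon/2}$.

*Suppose $v_t$ carries its signal or remainder part.* Its squared Frobenius norm is then at most $C$ or $p^{-\epsilon/2}$, respectively. It is independent of the $V_e$ on the upper legs of $v_t'$. The pendant multiplies the expected squared norm by at most:

- $C\theta^2p^{-(d-2-h)}\le Cp^{-\epsilon}$ for noise, by (5), (6) and (9);
- $p^{-\epsilon/2}$ for the remainder;
- $C$ for the signal.

Thus $\phi_t\le C$, and $\phi_t\le Cp^{-\epsilon/2}$ unless both nodes carry the signal.

We now apply (10). If every spine node carries noise, the bound is $Cp\cdot p^{-\epsilon L/2}\le Cp^{-\epsilon/2}$, by the choice of $L$. Otherwise take $t_0$ with a spine node that does not carry noise. Every factor in (10) is then at most $C$. Some pair is not all-signal, so one factor is at most $Cp^{-\epsilon/2}$. Summing over the terms proves (8).

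**Step 4 (Clipping preserves the signal).** Let $\bar V_e=V_e(V_e^\top V_e)^{-1/2}$. Let $\mathbf C^0$ be the network in which each node is $\mathbf S$ multiplied by the $\bar V_e$ of its legs. Then
$$\|\mathbf C^0\|_F\le1,\qquad \mathbf C^0\times_2P_+=\mathbf C^0\times_3P_-=\mathbf C^0.$$
By Step 1 and Lemma 2, each node of $\mathbf C^0$ is within $o(1)$ of the corresponding node of $\mathbf C^X$, with probability $1-o(1)$. So, after Markov's inequality, (8) shows that both $\mathbf C\times_2P_+-\mathbf C^0$ and $\mathbf C\times_3P_--\mathbf C^0$ have norm $o(1)$.

Put $\mathbf N=\mathbf C\times_2(I-P_+)\times_3(I-P_-)$. We have the identity
$$\mathbf C-\mathbf C^0-\mathbf N=(\mathbf C\times_2P_+-\mathbf C^0)+(\mathbf C\times_3P_--\mathbf C^0)\times_2(I-P_+).$$
Hence $\|\mathbf C-\mathbf C^0-\mathbf N\|_F=o(1)$ with probability $1-o(1)$.

In the mode-2 and mode-3 matricizations, $\mathbf C^0$ and $\mathbf N$ have orthogonal column spaces and orthogonal row spaces. Clipping therefore acts on the two separately. It fixes $\mathbf C^0$ and does not enlarge the row or column space of $\mathbf N$. So the two clippings send $\mathbf C^0+\mathbf N$ to $\mathbf C^0+\mathbf N'$, with $\mathbf N'\times_2P_+=0$.

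Clipping is the Frobenius projection onto a convex set, so it is nonexpansive. It follows that $\|\mathbf T\times_2P_+-\mathbf C^0\|_F=o(1)$, and
$$\|\mathbf T(a,\cdot,\cdot)\|\ge\|\mathbf C^0(a,\cdot,\cdot)\|-o(1)\quad\text{for every unit }a.\tag{11}$$
The second clipping multiplies mode 3 by a contraction. Therefore both $\|\mathcal M_2(\mathbf T)\|$ and $\|\mathcal M_3(\mathbf T)\|$ are at most one.

**Step 5 (The signal network is large).** Fix a unit $\alpha_1\in\mathbb R^{r_1}$. Choose unit vectors $\alpha_2,\dots,\alpha_d$ maximizing $\gamma=\mathbf S(\alpha_1,\dots,\alpha_d)$. Since $\|\mathbf S\times_1\alpha_1^\top\|_F\ge\lambda$,
$$\gamma\ge\lambda r^{-(d-1)/2}.\tag{12}$$

Contract $e_0$ and each upper or lower leg $e$ of $\mathbf C^0$ with $\bar V_e\alpha_k$, where $k$ is the mode of $e$. In core coordinates, each pendant becomes the vector $w=\mathbf S(\alpha_1,\alpha_2,\cdot,\alpha_4,\dots,\alpha_d)$. Each spine node then becomes the matrix $M=\mathbf S(\cdot,\cdot,w,\alpha_4,\dots,\alpha_d)$, and
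$$\alpha_1^\top M\alpha_2=\|w\|^2\ge\gamma^2.$$
What remains on $e_L$ is $\alpha_1^\top MM^\top M\cdots$, with $L$ factors. By Jensen's inequality its squared norm is
$$\alpha_1^\top(MM^\top)^L\alpha_1\ge\|M^\top\alpha_1\|^{2L}\ge\gamma^{4L}.$$
Hence
$$\|\mathbf C^0(\bar V_{e_0}\alpha_1,\cdot,\cdot)\|\ge\gamma^{2L}.\tag{13}$$

**Step 6 (Rounding).** Take a $\delta$-net of bounded size for the unit sphere of $\mathrm{span}(V_{e_0})$. We have $\dim H_++\dim H_-\le2p^{dL}$. By Lemma 3 and the number of repetitions, the following holds with probability $1-o(1)$. For every net point $a'$, some output $x$ satisfies $\langle x,a'\rangle\ge\|\mathbf T(a',\cdot,\cdot)\|-\delta$.

Both sides are 1-Lipschitz in $a'$. By (11) and (13), for every $\alpha_1$ some output has
$$\langle x,\bar V_{e_0}\alpha_1\rangle\ge\gamma^{2L}-3\delta-o(1).$$
After padding,
$$\langle x,U_1\alpha_1\rangle=(|J_{e_0}|/p)^{1/2}\langle x,V_{e_0}\alpha_1\rangle\ge\gamma^{2L}-5\delta .$$
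By (3) and (12), this is at least $2\gamma_0-5\delta\ge\gamma_0$. In rank one, $\gamma=\|\mathbf S\|_F$, so $\gamma^{2L}\ge1-2\delta$ and the bound is $1-7\delta$. $\square$

### 5.3 Proof of Proposition 1 when $s\le\sqrt p$

Let $I_k$ be the row support of $U_k$.

**Step 1 (Choosing the fibers).** Work first before the $\Pi_k$ are applied. The mode-1 fiber of the signal with index $J=(j_2,\dots,j_d)$ is $U_1^0c_J$ for some $c_J\in\mathbb R^{r_1}$. At most $s^{d-1}$ of the $c_J$ are nonzero. By (3) and (C1), for every unit $y$, every mode $l\ge2$ and every $j$,
$$\sum_J\langle y,c_J\rangle^2\ge\frac1{4\kappa^2},\qquad\sum_{J:\,j_l=j}\|c_J\|^2\le\frac{\log^2p}s=o(1),\qquad\|c_J\|^2\le\Big(\frac{\log^2p}s\Big)^{d-1}.$$
So we can avoid any bounded set of coordinates and still find $J$ with $\langle y,c_J\rangle^2\ge cs^{1-d}$.

Build $m$ groups of $r_1$ fibers greedily. Each new fiber avoids all coordinates used so far, and $y$ is taken orthogonal to the earlier $c_J$ in its group. The Gram determinant of each group is at least $(cs^{1-d})^{r_1}$. With the upper bound on $\|c_J\|$, its least singular value is at least $s^{-(d-1)/2}(\log p)^{-C}$.

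Let $\hat I_1$ be the set that the procedure forms from the images of these fibers under the $\Pi_k$.

**Step 2 (No false inclusions).** If $i\notin I_1$, the $i$th slices of $\mathbf Y$ and $\mathbf Z$ agree. Fix any $i$ whose slice of $\mathbf Z$ has at most $2p^{d-1-\epsilon/2}$ large entries.

The chosen fibers use distinct coordinates. So, given the earlier ones, each has a position uniform over at least $(p-mr)^{d-1}$ possibilities. The probability that every group meets a large entry of this slice is at most $(Cp^{-\epsilon/2})^m\le Cp^{-2}$. A union bound over $i$ gives $\hat I_1\subset I_1$ with probability $1-o(1)$.

**Step 3 (Little signal is lost).** By (3), $\mathbf Z$ has at most $p^{d-\epsilon}$ large entries. So at most $p^{1-\epsilon/2}$ of its slices have more than $p^{d-1-\epsilon/2}$ large entries. A slice of $\mathbf X$ has at most $s^{d-1}\le p^{d-1-\epsilon/2}$ nonzero entries, so only those slices can be crowded. A given row of $U_1^0$ therefore lands on a crowded index with probability at most $p^{-\epsilon/2}$.

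Consider a row of norm at least $p^{-\epsilon/4}s^{-1/2}$. By Step 1, each group has a fiber whose signal entry in this row is at least
$$p^{-\epsilon/4}s^{-d/2}(\log p)^{-C}\ge2\tau$$
in absolute value. That entry lands at a uniform position, where $\mathbf Z$ is large with probability at most $p^{-\epsilon}$. So the row is missed with probability at most $Cp^{-\epsilon/2}$.

The other rows have total squared norm at most $p^{-\epsilon/2}$. Thus
$$\mathbb E\big\|(U_1)_{[I_1\setminus\hat I_1,:]}\big\|_F^2\le Cp^{-\epsilon/2}.$$

**Step 4 (Conclusion).** The same holds in every mode. Also, the restriction of $\mathbf Z$ to $I_1\times\cdots\times I_d$ has expected squared norm at most $s^d\sigma^2\le p^{-2\epsilon}$. So, with probability $1-o(1)$, the restriction of $\mathbf Y$ to $\hat I_1\times\cdots\times\hat I_d$ is within $o(1)$ of $\mathbf X$ in Frobenius norm.

Since $\lambda\ge1/(2\kappa)$, its leading singular subspaces are within $o(1)$ of the $U_k$. Every unit $a\in\mathrm{span}(U_k)$ then has inner product at least $(1-o(1))/\sqrt{r_k}$ with one of the signed singular vectors. This gives both claims. $\square$

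### 5.4 Proofs of Theorems 1 and 2

Theorem 2 is the last assertion of Proposition 1. For Theorem 1, work on the event of Proposition 1, in the original scale. The argument is deterministic. Write $\eta=\|\mathbf Z\|_{(s)}$.

**Step 1 (Truncation).** The entries dropped in forming $\mathcal L_k'$ are at most $(qs)^{-1/2}$ in absolute value. A unit $a\in\mathrm{span}(U_k)$ has $\|a\|_1\le\sqrt s$. So truncation changes the inner product by at most $q^{-1/2}\le\gamma_0/2$. The lists $\mathcal L_k'$ thus satisfy Proposition 1 with $\gamma_0/2$.

For a tuple $x_{-k}$, let $w\in\mathrm{span}(U_k)$ be the contraction of $\mathbf X$ with $x_{-k}$. Let $\hat w$ be the corresponding element of $\mathcal W_k$. Let $y$ be the contraction of $\mathbf Y$ with $x_{-k}$, restricted to the union of the supports of $w$ and $\hat w$. Then $\hat w$ is a best $s$-sparse approximation of $y$. By (1),
$$\|\hat w-w\|\le2\|y-w\|\le C\eta.\tag{14}$$

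**Step 2 (A good candidate exists).** Fix a unit $a\in\mathrm{span}(U_k)$. As in (12), there are unit vectors in the other modes at which $\mathbf X\times_ka^\top$ has value at least $\lambda r^{-(d-1)/2}$.

Replace these vectors by list elements, one at a time. In each mode $l$, the value is the inner product with a vector in $\mathrm{span}(U_l)$. So each replacement retains at least a fraction $\gamma_0/2$ of the value. Hence some $w$ has $\langle w,a\rangle\ge c\lambda$.

Greedily choose $r_k$ such vectors, each at distance at least $c\lambda$ from the span of the earlier ones. They form a matrix $W_k$ whose columns have norm at most $\kappa\lambda$. The determinant bound then gives $\sigma_{r_k}(W_k)\ge c\lambda$.

Let $\hat P_k$ project onto the span of the corresponding vectors $\hat w$. By (14),
$$\|(I-\hat P_k)U_k\|\le\|(I-\hat P_k)W_k\|/\sigma_{r_k}(W_k)\le C\eta/\lambda .$$
The range of $\hat P_k$ has dimension at most $r$ and is supported on at most $rs$ coordinates. By (1) and (C2), the resulting candidate $\mathbf X^\circ$ satisfies
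$$\|\mathbf X^\circ-\mathbf X\|_F\le\sum_k\|(I-\hat P_k)U_k\|\,\|\mathbf X\|_F+r^{d/2}\|\mathbf Z\|_{(rs)}\le C\eta .$$

**Step 3 (Selection).** The difference $\hat{\mathbf X}-\mathbf X^\circ$ has Tucker ranks at most $2r$, with loadings supported on at most $2rs$ rows. By the minimality of $\hat{\mathbf X}$ and (1),
$$\|\hat{\mathbf X}-\mathbf X\|_F^2\le\|\mathbf X^\circ-\mathbf X\|_F^2+2\langle\mathbf Z,\hat{\mathbf X}-\mathbf X^\circ\rangle\le C\eta^2+C\eta\|\hat{\mathbf X}-\mathbf X^\circ\|_F .$$
This gives $\|\hat{\mathbf X}-\mathbf X\|_F\le C\eta$. Finally, $\mathrm{span}(\hat U_k)$ contains the columns of $\mathcal M_k(\hat{\mathbf X})$, so
$$\lambda\|\sin\Theta(\hat U_k,U_k)\|_F\le\|(I-\hat U_k\hat U_k^\top)\mathcal M_k(\mathbf X)\|_F\le\|\hat{\mathbf X}-\mathbf X\|_F.\qquad\square$$

### 5.5 Proofs of Theorem 3 and the Corollaries

Let $\xi=\max_k\|\mathcal M_k(\mathbf Z)U_{-k}\|_F$. Always $\xi\le C\|\mathbf Z\|$. By Lemma 1(a), $\mathbb E\xi^2\le C\sigma^2p$.

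Let $\beta$ be the largest Frobenius $\sin\Theta$ error of the current iterates. By Theorem 1, initially $\beta\le C\|\mathbf Z\|/\lambda\le1/2$ if $c_0$ is small.

When $\beta\le1/2$, we have $\sigma_{r_k}(\mathcal M_k(\mathbf X)\hat U_{-k})\ge2^{-d}\lambda$. Each $\hat U_l$ is within $\sqrt2\beta$ of a rotation of $U_l$. Replacing them one at a time gives
$$\|\mathcal M_k(\mathbf Z)\hat U_{-k}\|_F\le\xi+C\beta\|\mathbf Z\|.\tag{15}$$

If $A$ has rank $r_k$ and $P$ projects onto $\mathrm{SVD}_{r_k}(A+E)$, then $\|(I-P)A\|_F\le2\|E\|_F$ by the Eckart–Young theorem. For small $c_0$, the error after one round is therefore at most
$$C(\xi+\beta\|\mathbf Z\|)/\lambda\le C\xi/\lambda+\beta/2\le1/2 .$$

Since $\|\mathbf Z\|\le\sigma p^{d/2}$, after $\lceil d\log_2p\rceil$ rounds we have $\beta\le C(\xi+\sigma)/\lambda$. By (15) and (C2),
$$\|\check{\mathbf X}-\mathbf X\|_F\le d\beta\|\mathbf X\|_F+\xi+C\beta\|\mathbf Z\|\le C(\xi+\sigma).$$
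Markov's inequality for $\xi^2$ proves Theorem 3.

For Corollary 1, each of the $p^{d-1}$ fibers of $\mathbf Z$ has norm at most $\|\mathbf Z\|$. So $\sigma\le\|\mathbf Z\|/\sqrt p$, which gives (C3). The condition $\|\mathbf Z\|\le c_0\lambda$ holds for large $p$.

For Corollary 2, fix $j$ and let $\mathbf Z$ be $\mathbf Y$ minus the $j$th component. It is independent of that component, and $\mathbb E\|\mathbf Z\|_F^2\le2p^{d/2-3\epsilon}$. So (C1)–(C3) hold with probability $1-o(1)$, and Theorem 2 applies. The expected fraction of missed components is $o(1)$, and Markov's inequality finishes the proof. $\square$

## 6 Technical Lemmas

**Lemma 1 (Signed permutations).**

*(a) Let $V=\Gamma V^0$, where $V^0$ is fixed with $n$ rows and $\Gamma$ is a uniform signed permutation. For every fixed matrix $A$ with $n$ rows,*
$$\mathbb E\|V^\top A\|_F^2=n^{-1}\|V^0\|_F^2\|A\|_F^2 .$$

*(b) Let $U=\Pi U^0$ with $U^0\in\mathbb O_{p,r}$ and $\Pi$ a uniform signed permutation. Let $V=(p/|J|)^{1/2}U_{[J,:]}$ for a fixed $J\subset[p]$. Then*
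$$\mathbb E\|V^\top V-I\|_F^2\le\frac{rp}{|J|}\max_i\|U^0_{[i,:]}\|^2 .$$

*Proof.* For (a), the random signs make $\mathbb E\,VV^\top$ diagonal, and the permutation makes its diagonal constant. Its trace is $\|V^0\|_F^2$. Taking $V^0$ orthonormal gives the version for projectors.

For (b), $V^\top V$ has mean $I$. It equals $p/|J|$ times a sum of $|J|$ row outer products sampled without replacement. Its variance is at most that under sampling with replacement, which is at most $(p/|J|)\sum_i\|U^0_{[i,:]}\|^4$. $\square$

**Lemma 2 (Stability of the filter).** *In the setting of Section 5.2, let $e$ be the mode-$k$ leg of a node $v$. Put $A=\mathcal M_k(\mathbf Z^v)$, $B=\mathcal M_k(\mathbf X^v)$, $F=F(A)$ and $F'=F(A+B)$. Then*
$$\mathbb E\|(F'-F)(A+B)\|_F^2\le Cp^{-\epsilon}\theta^{-2},\qquad\mathbb E\|(I-F)V_e\|_F^2\le Cp^{-\epsilon}.$$

*Proof.* Write $B=V_e\mathcal M_k(\mathbf S)V_{-e}^\top$, where $V_{-e}$ is the Kronecker product over the other legs of $v$. The resolvent identity gives
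$$F'-F=-\theta^{-2}F'(AB^\top+BA^\top+BB^\top)F .$$
We have $\|F'\|\le1$, $\|B\|_F\le C$ and $\|F(A+B)\|\le C\theta$. Hence
$$\|(F'-F)(A+B)\|_F\le C\theta^{-1}\|AV_{-e}\|_F+C\theta^{-2}\big(\|V_e^\top FA\|_F+1\big).$$
By (4) and (5),
$$\mathbb E\|AV_{-e}\|_F^2\le Cp^{1-d/2-2\epsilon}\le Cp^{-\epsilon},\qquad\mathbb E\|V_e^\top FA\|_F^2\le Cp^{-\epsilon}\theta^2 .$$
Together with $\theta^{-2}\le p^{-\epsilon}$, this proves the first bound.

For the second, $\|I-F\|_F^2\le\mathrm{tr}(I-F)\le\theta^{-2}\|A\|_F^2\le Cp^{1-\epsilon}$. Now apply (5). $\square$

The last lemma is the rounding argument of Ma et al. (2016) and Schramm and Steurer (2017). It uses the following bound (Tropp, 2012, Theorem 1.5). Let $T_i$ be $n_1\times n_2$ matrices with $\sum T_iT_i^\top\preceq I$ and $\sum T_i^\top T_i\preceq I$, and let $g_i$ be independent standard Gaussians. Then
$$\mathbb P\Big(\Big\|\sum_ig_iT_i\Big\|\ge\zeta\Big)\le(n_1+n_2)e^{-\zeta^2/2}.$$

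**Lemma 3 (Random contraction).** *Let $\mathbf T\in\mathbb R^{n\times n_1\times n_2}$ have $\|\mathcal M_2(\mathbf T)\|\le1$ and $\|\mathcal M_3(\mathbf T)\|\le1$. Put $N=n_1+n_2$ and fix a unit vector $a$. For standard Gaussian $g$, let $(y,z)$ be a leading singular pair of $\mathbf T(g,\cdot,\cdot)$, and let $x=\mathbf T(\cdot,y,z)$. Then $\|x\|\le1$. Moreover, with probability at least $\frac12(2N)^{-8/\delta^2}$,*
$$\langle x,a\rangle\ge\|\mathbf T(a,\cdot,\cdot)\|-\delta .$$

*Proof.* First, $\|x\|\le\|\mathcal M_2(\mathbf T)\|\le1$. Write $g=g_0a+g'$ with $g'\perp a$, and put $\zeta=\sqrt{2\log(2N)}$.

Apply Tropp's bound in an orthonormal basis of $a^\perp$. It gives $\|\mathbf T(g',\cdot,\cdot)\|\le\zeta$ with probability at least $1/2$. Independently, $g_0\ge2\zeta/\delta$ with probability at least $e^{-4\zeta^2/\delta^2}=(2N)^{-8/\delta^2}$. On both events,
$$g_0\langle x,a\rangle+\zeta\ge\mathbf T(g,y,z)=\|\mathbf T(g,\cdot,\cdot)\|\ge g_0\|\mathbf T(a,\cdot,\cdot)\|-\zeta .$$
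Dividing by $g_0$ proves the claim. $\square$
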